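\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hilb}[2]{\mathbf{Hilb}^{#2}_{#1}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title[Equations of the smoothable component]{The smoothable component of the Hilbert scheme requires equations of exponential degree}
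\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Evain and Roggero proved that every Hilbert scheme of a projective space is defined by linear and quadratic equations in Pl\"ucker coordinates. We prove that its principal component behaves in the opposite way. Any system of equations for the smoothable component of the Hilbert scheme of $d$ points in $\PP^N$, even a set-theoretic one, contains an equation of degree at least $2^{\min(N,\sqrt{2d})/6-3}$. This holds in every characteristic and in every standard embedding. It extends to arbitrary Hilbert polynomials, for each component whose general member has $d$ isolated reduced points.

As a consequence, the variety of $d\times d\times d$ tensors of border rank at most $d$ is not defined by equations of degree less than $2^{\sqrt{2d}/6-3}$. In particular, the degree bound in the theorem of Draisma and Kuttler cannot be polynomial in the rank. The proofs rest on an explicit configuration of points whose quadrics satisfy no relation of low degree.

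\section{Introduction}

Grothendieck's construction embeds the Hilbert scheme $\Hilb{\PP^N}{p}$ in a Grassmannian, by sending a subscheme to its equations of a large degree $R$. Equations for the image were given by Gotzmann \cite{Go}, Iarrobino and Kleiman \cite[Appendix C]{IK}, Haiman and Sturmfels \cite{HS}, and Brachat, Lella, Mourrain and Roggero \cite{BLMR}. Evain and Roggero \cite{ER} reached the lowest possible degrees: as soon as $R$ exceeds the Gotzmann number of $p$, equations of degree one and two suffice. In this respect a Hilbert scheme resembles a flag variety.

Unlike a flag variety, a Hilbert scheme is in general reducible, and one is often interested in a single component. For a constant polynomial $p=d$ this is the \emph{smoothable component}, the closure of the locus of $d$ distinct points. Iarrobino \cite{Ia} discovered by a dimension count that it need not be the whole Hilbert scheme. Deciding which finite schemes belong to it is a central problem of the subject, with applications to the complexity of matrix multiplication; see the survey \cite{Je2}. It is therefore natural to ask whether the smoothable component, too, has equations of low degree.

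The known cases are encouraging. For eight points in $\A^4$, smoothability is decided by a Pfaffian \cite{CEVV}. For Gorenstein algebras with Hilbert function $(1,6,6,1)$ it is decided by an invariant of degree ten \cite{Je1}. Erman and Velasco \cite{EV} obtained determinantal obstructions from syzygies, and showed that they characterize smoothability in the first nontrivial cases. In general, Ekedahl and Skjelnes \cite{ES} describe the component as a blow-up of the symmetric product, which gives a parametrization of it but no equations.

We show that the answer is negative, by an exponential margin. The ground field $\kk$ is algebraically closed, of any characteristic.

\begin{theoremA}
Let $13\le n\le N$. Let $\HH$ be an irreducible component of $\Hilb{\PP^N}{p}$ whose general member has at least $\binom{n+1}{2}-2$ isolated reduced points. Consider the Pl\"ucker embedding of $\Hilb{\PP^N}{p}$ in any degree $R$ at least equal to the Gotzmann number of $p$. Then there is a point of $\Hilb{\PP^N}{p}\setminus\HH$ that satisfies every equation of $\HH$ of degree less than
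\[
2^{\lfloor (n-7)/6\rfloor}.
\]
\end{theoremA}

Here an equation of $\HH$ is a form in the Pl\"ucker coordinates that vanishes at all points of $\HH$. If $\min(N,\sqrt{2d})>18$, we may take $p=d$ and $n=\min(N,\lfloor\sqrt{2d}\rfloor-1)$. We find that the smoothable component of $\Hilb{\PP^N}{d}$ is not cut out, even as a set and even inside the Hilbert scheme, by equations of degree less than
\[
2^{\min(N,\sqrt{2d})/6-3}.
\]
Increasing $R$ does not help. For nonconstant $p$, the theorem applies to the lexicographic component whenever the Gotzmann decomposition of $p$ has enough constant terms, since each of them contributes an isolated point to the general member \cite{RS}.

The second result concerns secant varieties. Let $\sigma_d\subset\kk^d\otimes\kk^d\otimes\kk^d$ be the variety of tensors of border rank at most $d$. Draisma and Kuttler \cite{DK} proved that there is a number $D(d)$ such that tensors of border rank at most $d$, of any format, are defined set-theoretically by equations of degree at most $D(d)$. Numerical computations of Hauenstein, Ikenmeyer and Landsberg \cite{HIL} indicate that individual secant hypersurfaces can have very large degree. We are not aware of an earlier superpolynomial lower bound for $D(d)$.

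\begin{theoremB}
Let $n\ge13$ and $d\ge\binom{n+1}{2}-2$. There is a commutative algebra of dimension $d$ whose multiplication tensor has border rank greater than $d$ and satisfies every equation of $\sigma_d$ of degree less than $2^{\lfloor (n-7)/6\rfloor}$. In particular $D(d)\ge 2^{\sqrt{2d}/6-3}$.
\end{theoremB}

Thus neither smoothability nor minimal border rank can be characterized by the vanishing of minors of matrices whose size, and the degree of whose entries, are bounded by a polynomial in $d$.

In the last section we prove upper bounds. For $N=R=d$, they place the degree needed to define the smoothable component between $2^{\sqrt{2d}/6-3}$ and $d^{2d^2}$. For the particular family of algebras that we use, the exponent in our lower bound is optimal up to a factor $O(\log n)$. The method does not give a growing bound when $N$ is fixed, and in particular the case of threefolds is not settled here.

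\subsection*{Overview of the proof}
We consider the algebras
\[
A_U=\kk[x_1,\dots,x_n]/\big((U)+(x_1,\dots,x_n)^3\big),
\]
where $U$ is a space of $n+3$ quadratic forms. They have dimension $d=\binom{n+1}{2}-2$. By Iarrobino's count, the general one is not smoothable. On the other hand, $A_U$ is smoothable if $U$ consists of the leading forms of the quadrics through $d$ general points. This use of leading forms is classical, and is the basis of \cite{CEVV} and \cite{EV}. The new point is that equations of low degree cannot distinguish these special spaces $U$ from arbitrary ones.

To prove it, we move one of the $d$ points and keep the others fixed. An equation then becomes an algebraic relation among the $n+4$ quadrics through the $d-1$ fixed points. If these quadrics have no relation of low degree, the equation remains true when evaluation at the moving point is replaced by an arbitrary linear functional. In Section \ref{sec:secant} we make this replacement for all the points, one after the other.

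By semicontinuity, it is enough to find one good configuration of $d-1$ points. In Section \ref{sec:quadrics} we construct one with coordinates $0$ and $1$, whose quadrics encode repeated squaring. Repeated squaring is a familiar source of exponential degrees; see Kayal \cite{Ka} for relations among polynomials, and Derksen and Makam \cite{DM} for invariants. What has to be arranged here is that the quadrics in question are \emph{all} the quadrics through a set of points.

\section{Generalities on embeddings and smoothability}

Let $R$ be at least the Gotzmann number of $p$. For $X\in\Hilb{\PP^N}{p}$, the restriction map $H^0\mathcal O_{\PP^N}(R)\to H^0\mathcal O_X(R)$ is surjective and has rank $p(R)$ \cite{Go}. Hence $H^0\mathcal O_X(R)^*$ is a subspace of $H^0\mathcal O_{\PP^N}(R)^*$. The Pl\"ucker coordinates of $X$ are the coordinates of the exterior product of a basis of this subspace. In general, we write $[M]$ for the exterior product of a basis of a subspace $M$. It is defined up to a nonzero scalar.

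A finite $\kk$-scheme, or its algebra, is \emph{smoothable} if it is the special fibre of a finite flat family over $\kk[[t]]$ with geometrically reduced generic fibre. We use the following two known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item A subscheme of $\PP^N$ of length $d$ belongs to the smoothable component of $\Hilb{\PP^N}{d}$ if and only if it is smoothable \cite{BJ}, \cite{CEVV}.
\item A commutative unital algebra of dimension $d$ is smoothable if and only if its multiplication tensor belongs to $\sigma_d$ \cite{BL}.
\end{enumerate}
\end{theorem}

We also use two standard facts on families of subschemes of $\PP^N$.

\begin{lemma}\label{lem:families}
\begin{enumerate}
\item A flat family over $\kk[[t]]$ with special fibre $X_1\sqcup X_2$ is the disjoint union of flat families with special fibres $X_1$ and $X_2$.
\item The number of isolated reduced points of the geometric fibres is a bounded and lower semicontinuous function on $\Hilb{\PP^N}{p}$.
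\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the lifting of idempotents for a proper scheme over a complete local ring. For the second, the isolated reduced points of the fibres form the locus where the universal family is \'etale over the base. This locus is open, so it is separated, \'etale and of finite type over the base, and \cite[18.2.8]{EGA} applies.
\end{proof}

In particular, $A\times\kk^m$ is smoothable if and only if $A$ is.

\begin{notation}\label{not}
In Sections \ref{sec:quadrics} to \ref{sec:GY} we fix integers $n$ and $j$ with $1\le j<\binom n2$, and we set
\[
s=n+j,\qquad r=\binom n2-j,\qquad d=1+n+r,\qquad L=\Big\lfloor\frac{n-4-j}{2j}\Big\rfloor .
\]
Whenever $L$ appears, we assume that $L\ge1$. Theorems A and B will come from the case $j=3$.

Let $S=\kk[x_0,\dots,x_n]$ and $E=S_2^*$. Note that $r+s=\binom{n+1}2$ and $\dim E=d+s$. For $v\in\kk^{n+1}$ we denote by $\ev_v\in E$ the evaluation at $v$.
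\end{notation}

\section{A linear system of quadrics}\label{sec:quadrics}

The purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:config}
There are $d-1$ points of $\kk^{n+1}$ such that the space $W\subset S_2$ of quadratic forms vanishing at them has dimension $s+1$, and the multiplication map $\Sym^\delta W\to S_{2\delta}$ is injective for every $\delta<2^L$.
\end{proposition}

Put $e=n-4-j(2L+1)\ge0$. We rename the $n+1$ variables of $S$ as
\[
z,\ u_0,\ u_1,\ w_0,\ w_1,\qquad c_1,\dots,c_e,
\]
\[
a_{h,0},\dots,a_{h,L},\qquad b_{h,0},\dots,b_{h,L-1}\qquad(1\le h\le j).
\]
The indices of $u$ and $w$ are read modulo $2$.

\begin{definition}
Let $W\subset S_2$ be spanned by the binomials
\[
B_{h,i}=u_ib_{h,i}-u_ia_{h,i},\qquad C_{h,i}=w_ia_{h,i+1}-a_{h,i}b_{h,i},
\]
for $1\le h\le j$ and $0\le i<L$, together with the monomials
\begin{equation}\label{eq:monomials}
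u_0u_1,\quad zu_0,\quad zu_1,\quad zw_0,\quad zw_1,\quad zc_l,\quad za_{h,0},\quad za_{h,L},
\end{equation}
for $1\le l\le e$ and $1\le h\le j$. Let $\mathcal M$ be the set of monomials occurring in these generators.
\end{definition}

The monomials of $\mathcal M$ are squarefree, and each occurs in exactly one generator. So the generators are linearly independent, and
\[
\dim W=2jL+5+e+2j=s+1,\qquad |\mathcal M|=s+1+2jL .
\]

For a set $T$ of variables, let $v_T\in\kk^{n+1}$ be the point at which the variables of $T$ equal $1$ and the others equal $0$. We use the following sets:
\begin{enumerate}
\item[(a)] the support of each quadratic monomial that is not in $\mathcal M$;
\item[(b)] the sets $T_{h,i}=\{a_{h,i},\,b_{h,i},\,w_i,\,a_{h,i+1}\}$, for $1\le h\le j$ and $0\le i<L$;
\item[(c)] the sets $T_{h,i}\cup\{u_i\}$, for the same indices.
\end{enumerate}
Their number is $(d+s-|\mathcal M|)+2jL=d-1$.

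\begin{lemma}\label{lem:complete}
A quadratic form vanishes at these $d-1$ points $v_T$ if and only if it belongs to $W$.
\end{lemma}

\begin{proof}
We list the monomials of $\mathcal M$ that do not vanish at $v_T$. In case (a) there are none. In case (b) they are the two monomials of $C_{h,i}$. Indeed $w_ia_{h,i}\notin\mathcal M$, because $w_i\ne w_{i-1}$. In case (c) they are the monomials of $C_{h,i}$ and of $B_{h,i}$. Indeed $u_iw_i\notin\mathcal M$, and $u_ia_{h,i+1}\notin\mathcal M$ because $u_i\ne u_{i+1}$. All the listed monomials take the value $1$. Hence the generators of $W$ vanish at all the points.

Conversely, let $f\in S_2$ vanish at all the points. The one-element sets of type (a) show that $f$ contains no square of a variable. The two-element sets of type (a) then show that $f$ is a combination of monomials of $\mathcal M$. By (b), the two monomials of each $C_{h,i}$ have opposite coefficients in $f$. By (c), the same then holds for each $B_{h,i}$. Thus $f\in W$.
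\end{proof}

\begin{lemma}\label{lem:norelation}
If $\delta<2^L$, the monomials of degree $\delta$ in the generators of $W$ are linearly independent in $S$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the ring of Laurent polynomials in $z,u_0,u_1,w_0,w_1$, the $c_l$ and the $a_{h,0}$. Introduce new variables $\beta_{h,i}$ and $\gamma_{h,i}$, for $1\le h\le j$ and $0\le i<L$. Define a homomorphism $S\to\Lambda[\beta,\gamma]$ by the recursive substitutions
\[
b_{h,i}=(1+\beta_{h,i})\,a_{h,i},\qquad a_{h,i+1}=(1+\gamma_{h,i})\,a_{h,i}b_{h,i}\,w_i^{-1}.
\]
It is enough to prove linear independence after this substitution, under which
\[
B_{h,i}=\beta_{h,i}\,u_ia_{h,i},\qquad C_{h,i}=\gamma_{h,i}\,a_{h,i}b_{h,i}.
\]
For a nonzero $f\in\Lambda[\beta,\gamma]$, let $\ini(f)$ be its part of lowest total degree in $\beta,\gamma$. This operation is multiplicative, and
\[
\ini(b_{h,i})=\ini(a_{h,i}),\qquad \ini(a_{h,i+1})=\ini(a_{h,i})^2\,w_i^{-1}.
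\]
So $\ini(a_{h,i})$ is the product of $a_{h,0}^{2^i}$ and a Laurent monomial in $w_0,w_1$. In particular, $\ini(g)$ is a Laurent monomial for each generator $g$ of $W$. Elements whose initial parts are distinct Laurent monomials are linearly independent. It therefore suffices to show that a relation
\[
\prod_g\ini(g)^{\nu(g)}=1,\qquad \nu(g)\in\mathbb Z,\quad|\nu(g)|<2^L,
\]
forces $\nu=0$.

The variable $\beta_{h,i}$ occurs only in $\ini(B_{h,i})$, and $\gamma_{h,i}$ occurs only in $\ini(C_{h,i})$. Hence $\nu$ vanishes on the binomials, and only the generators \eqref{eq:monomials} remain. The exponent of $a_{h,0}$ now gives
\[
\nu(za_{h,0})+2^L\,\nu(za_{h,L})=0 .
\]
Since $|\nu(za_{h,0})|<2^L$, both terms are zero. Next, the exponents of $c_l$, $w_0$ and $w_1$ show that $\nu$ vanishes on $zc_l$, $zw_0$ and $zw_1$. Finally, the monomials $u_0u_1$, $zu_0$ and $zu_1$ are multiplicatively independent. So $\nu=0$.
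\end{proof}

Proposition \ref{prop:config} follows from Lemmas \ref{lem:complete} and \ref{lem:norelation}. Since $W$ has codimension $d-1$ in $S_2$, the evaluations at the $d-1$ points are linearly independent.

\section{Forms vanishing on secant spaces}\label{sec:secant}

We now consider the subspaces of $E$ spanned by $d$ evaluations. They form a subvariety of dimension at most $nd$ in a Grassmannian of dimension $sd$. The next result says that this subvariety lies on no hypersurface section of low degree.

\begin{proposition}\label{prop:secant}
Let $\Phi$ be a form of degree $\delta<2^L$ on $\wedge^dE$. Assume that
\[
\Phi(\ev_{v_1}\wedge\dots\wedge\ev_{v_d})=0\qquad\text{for all }v_1,\dots,v_d\in\kk^{n+1}.
\]
Then $\Phi(\lambda_1\wedge\dots\wedge\lambda_d)=0$ for all $\lambda_1,\dots,\lambda_d\in E$.
\end{proposition}

\begin{proof}
We show by induction on $i$ that $\Phi$ vanishes on every exterior product of $i$ arbitrary functionals and $d-i$ evaluations. The case $i=0$ is the hypothesis. Assume the statement for some $i<d$, and consider the affine space
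\[
\mathcal T=E^i\times(\kk^{n+1})^{d-1-i}.
\]
A point $\tau\in\mathcal T$ determines $d-1$ functionals, of which the last $d-1-i$ are evaluations. Let $\omega_\tau\in\wedge^{d-1}E$ be their exterior product, $M_\tau\subset E$ their span, and $W_\tau\subset S_2$ the annihilator of $M_\tau$.

Let $\mathcal T^\circ$ be the set of those $\tau$ for which $\omega_\tau\ne0$ and $\Sym^\delta W_\tau\to S_{2\delta}$ is injective. The spaces $W_\tau$ form a vector bundle on the open set where $\omega_\tau\neq0$, so $\mathcal T^\circ$ is open. It is not empty, because we may take as the $d-1$ functionals the evaluations at the points of Proposition \ref{prop:config}.

Fix $\tau\in\mathcal T^\circ$. The function $\lambda\mapsto\Phi(\lambda\wedge\omega_\tau)$ is a form of degree $\delta$ on $E/M_\tau=W_\tau^*$, that is, an element $\phi_\tau$ of $\Sym^\delta W_\tau$. Its image in $S_{2\delta}$ is the polynomial
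\[
v\longmapsto\Phi(\ev_v\wedge\omega_\tau),
\]
which is zero by the induction hypothesis. By injectivity, $\phi_\tau=0$. Thus $\Phi(\lambda\wedge\omega_\tau)=0$ for all $\lambda\in E$ and $\tau\in\mathcal T^\circ$. By density the same holds for all $\tau\in\mathcal T$, which is the statement for $i+1$.
\end{proof}

\section{The varieties $\G$ and $\Y$}\label{sec:GY}

Let $P=\kk[x_1,\dots,x_n]$ be the coordinate ring of the chart $\A^n=\{x_0=1\}$ of $\PP^n$, and let $\mathfrak m=(x_1,\dots,x_n)$. Let $\G$ be the Grassmannian of $s$-dimensional subspaces $U\subset P_2$. For $U\in\G$ we set
\[
A_U=P/\big((U)+\mathfrak m^3\big),\qquad Z_U=\Spec A_U\subset\A^n .
\]
This algebra has Hilbert function $(1,n,r)$ and dimension $d$. The following is an instance of Iarrobino's argument \cite{Ia}.

\begin{lemma}\label{lem:count}
If $jr\ge n^2$, then $Z_U$ is not smoothable for general $U\in\G$.
\end{lemma}

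\begin{proof}
Translating the support gives an injective morphism $\G\times\A^n\to\Hilb{\PP^n}{d}$. Its image consists of nonreduced schemes and has dimension
\[
rs+n=nd+(jr-n^2)\ge nd .
\]
The nonreduced schemes in the smoothable component form a subset of dimension less than $nd$. So some $Z_U$ is not smoothable, and this is an open condition on $U$.
\end{proof}

The decomposition $S_2=x_0S_1\oplus P_2$ induces a decomposition $E=E_1\oplus E_0$, with $E_1=(x_0S_1)^*$ of dimension $n+1$ and $E_0=P_2^*$. The annihilator $U^\perp\subset E_0$ of $U\in\G$ has dimension $r$, and $U\mapsto[U^\perp]\in\wedge^rE_0$ is the Pl\"ucker embedding of $\G$. Consider the linear projection
\[
\pi:\wedge^dE\longrightarrow\wedge^{n+1}E_1\otimes\wedge^rE_0\simeq\wedge^rE_0 .
\]
If a $d$-dimensional subspace $M\subset E$ projects onto $E_1$, then, up to a nonzero scalar,
\begin{equation}\label{eq:pi}
\pi([M])=[M\cap E_0].
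\end{equation}
This is seen by completing a basis of $M\cap E_0$ to a basis of $M$.

Let $\Gamma\subset\A^n$ be a set of $d$ general points. They impose independent conditions on quadrics and do not lie in a hyperplane. Hence the polynomials of degree at most two vanishing on $\Gamma$ form a space of dimension $s$, and their quadratic parts form a space $U(\Gamma)\in\G$. If $M_\Gamma\subset E$ is spanned by the evaluations at the points of $\Gamma$, then $M_\Gamma$ projects onto $E_1$ and
\begin{equation}\label{eq:UGamma}
M_\Gamma\cap E_0=U(\Gamma)^\perp .
\end{equation}

\begin{definition}
Let $\Y\subset\G$ be the closure of the set of the points $U(\Gamma)$. It is an irreducible variety.
\end{definition}

\begin{lemma}\label{lem:smoothable}
The scheme $Z_U$ is smoothable for every $U\in\Y$.
\end{lemma}

\begin{proof}
The flat limit of the rescaled sets $t\Gamma$ as $t\to0$ is defined by the ideal $J$ of the forms of highest degree of the polynomials vanishing on $\Gamma$. This ideal contains $U(\Gamma)$. It also contains $\mathfrak m^3$, because every function on $\Gamma$ is the restriction of a polynomial of degree at most two. Both $J$ and $(U(\Gamma))+\mathfrak m^3$ have colength $d$, so they are equal. Hence $Z_{U(\Gamma)}$ belongs to the smoothable component, which is closed.
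\end{proof}

\begin{theorem}\label{thm:core}
A form of degree less than $2^L$ in the Pl\"ucker coordinates of $\G$ that vanishes on $\Y$ vanishes on all of $\G$.
\end{theorem}

\begin{proof}
Let $F$ be such a form on $\wedge^rE_0$, and put $\Phi=F\circ\pi$. By \eqref{eq:pi} and \eqref{eq:UGamma}, $\Phi$ vanishes on the exterior product of $d$ general evaluations, and therefore on the product of any $d$ evaluations. By Proposition \ref{prop:secant}, it vanishes on every decomposable vector. Applying \eqref{eq:pi} to $M=E_1\oplus U^\perp$, we obtain $F([U^\perp])=0$ for every $U\in\G$.
\end{proof}

\section{The proofs of Theorems A and B}

In this section $j=3$ and $n\ge13$, so that $L=\lfloor(n-7)/6\rfloor\ge1$. We write
\[
d_0=\binom{n+1}2-2
\]
for the length of the schemes $Z_U$. We have $3r-n^2=(n-6)(n+3)/2>0$. By Lemma \ref{lem:count}, we may fix $U_0\in\G$ such that $Z_{U_0}$ is not smoothable.

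\begin{proof}[Proof of Theorem A]
Let $\rho\ge d_0$ be the maximal number of isolated reduced points of a member of $\HH$. By Lemma \ref{lem:families}(2), it is attained on a dense open subset $\HH^\circ$ of $\HH$. Choose $X\in\HH^\circ$ lying on no other component of the Hilbert scheme, and write $X=X'\sqcup\Gamma$, where $\Gamma$ consists of $d_0$ reduced points.

Choose coordinates on $\PP^N$ such that $o=(1:0:\dots:0)\notin X'$, and embed $\PP^n$ in $\PP^N$ by the first $n+1$ coordinates. Each $Z_U$ is then supported at $o$, and we obtain points
\[
X_U=X'\sqcup Z_U\in\Hilb{\PP^N}{p},\qquad U\in\G .
\]

\smallskip
\noindent{\bf Claim 1.} \emph{If $U\in\Y$, then $X_U\in\HH$.}

The schemes $X'\sqcup\Gamma'$, where $\Gamma'$ is a set of $d_0$ points outside $X'$, form an irreducible family containing $X$. So they all belong to $\HH$. By Lemma \ref{lem:smoothable}, $X_U$ is a limit of such schemes.

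\smallskip
\noindent{\bf Claim 2.} \emph{The point $X_{U_0}$ does not belong to $\HH$.}

Otherwise there is a morphism $\Spec\kk[[t]]\to\HH$ sending the closed point to $X_{U_0}$ and the generic point into $\HH^\circ$. By Lemma \ref{lem:families}(1), the corresponding family is $\mathcal X'\sqcup\mathcal Z$, with special fibres $X'$ and $Z_{U_0}$. Since $Z_{U_0}$ is not smoothable, the geometric generic fibre of $\mathcal Z$ has fewer than $d_0$ reduced points. Hence that of $\mathcal X'$ has more than $\rho-d_0$ isolated reduced points.

Now consider the disjoint union of $\mathcal X'$ with the constant family $\Gamma$. Its special fibre is $X$, which lies only on $\HH$. So its generic fibre belongs to $\HH$. But the geometric generic fibre has more than $\rho$ isolated reduced points, a contradiction.

\smallskip
\noindent{\bf Claim 3.} \emph{The Pl\"ucker coordinates of $X_U$ are linear forms in those of $U$.}

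To a form of degree $R$ on $\PP^N$ associate its restriction to $\A^n$, which is an element of $P$. Taking the quadratic part of this restriction and dualizing, we obtain a linear map $\iota:E_0\to H^0\mathcal O_{\PP^N}(R)^*$. The space $H^0\mathcal O_{X_U}(R)^*$ is the direct sum of three subspaces: $H^0\mathcal O_{X'}(R)^*$, the span of the $n+1$ functionals giving the constant and linear coefficients of the restriction, and $\iota(U^\perp)$. The first two do not depend on $U$. If $\eta$ is the exterior product of a basis of their sum, the Pl\"ucker vector of $X_U$ is
\[
\eta\wedge(\wedge^r\iota)([U^\perp]),
\]
which is linear in $[U^\perp]$.

\smallskip
Let now $f$ be an equation of $\HH$ of degree less than $2^L$. By Claim 3, it restricts to a form of the same degree on $\G$. This form vanishes on $\Y$ by Claim 1, and hence on $\G$ by Theorem \ref{thm:core}. So $f$ vanishes at $X_{U_0}$, which lies outside $\HH$ by Claim 2.
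\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $r$ quadratic monomials forming a basis of $P_2/U_0$, and let $\Delta$ be the corresponding Pl\"ucker coordinate of $\G$. On the chart $\G^\circ=\{\Delta\ne0\}$, these monomials together with $1,x_1,\dots,x_n$ form a basis of $A_U$. Let
\[
T_U\in\kk^d\otimes\kk^d\otimes\kk^d
\]
be the multiplication tensor of $A_U\times\kk^{d-d_0}$ in this basis, completed by the standard basis of $\kk^{d-d_0}$. By Cramer's rule, each entry of $T_U$ is $0$, $1$ or $\pm\Delta'/\Delta$ for a Pl\"ucker coordinate $\Delta'$. By Theorem \ref{thm:known}(2), $T_U\in\sigma_d$ if and only if $A_U$ is smoothable. In particular $T_{U_0}\notin\sigma_d$.

Let $f$ be a polynomial of degree $\delta<2^L$ vanishing on $\sigma_d$. Then $\Delta^\delta f(T_U)$ is given by a form $F$ of degree $\delta$ in the Pl\"ucker coordinates of $\G$. By Lemma \ref{lem:smoothable}, $F$ vanishes on $\Y\cap\G^\circ$. This set is not empty, by Theorem \ref{thm:core} applied to the linear form $\Delta$, so it is dense in $\Y$. A second application of Theorem \ref{thm:core} shows that $F$ vanishes on $\G$. Hence $f(T_{U_0})=0$.

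The bound on $D(d)$ is trivial if $\sqrt{2d}\le18$. Otherwise it follows by taking $n=\lfloor\sqrt{2d}\rfloor-1$.
\end{proof}

\section{Upper bounds and an example}

We first observe that a singly exponential degree is always enough.

\begin{proposition}\label{prop:upper}
In the Pl\"ucker embedding of degree $R\ge d$, the smoothable component of $\Hilb{\PP^N}{d}$ is defined set-theoretically by equations of degree at most $(Rd)^{Nd}$.
\end{proposition}

\begin{proof}
The component is the closure of the image of a generically finite rational map from $(\PP^N)^d$, given by sections of $\mathcal O(R,\dots,R)$. So its degree is at most
\[
R^{Nd}\,\frac{(Nd)!}{(N!)^d}\le(Rd)^{Nd}.
\]
An irreducible projective variety of degree $\delta$ is an intersection of hypersurfaces of degree at most $\delta$, namely of cones over it \cite{Mu}.
\end{proof}

Next we show that Theorem \ref{thm:core} is close to optimal. We return to Notation \ref{not}, with $j$ arbitrary.

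\begin{proposition}\label{prop:sharp}
Assume that $\kappa=jr-n^2-n$ is positive. For every integer $\delta>(3r+3s)^{rs/\kappa}$, the smoothable component of $\Hilb{\PP^n}{d}$ has an equation of degree $\delta$ that does not vanish at $Z_U$ for general $U\in\G$.
\end{proposition}

\begin{proof}
By the postulation formula for Grassmannians \cite{Ho}, the part of degree $\delta$ of the homogeneous coordinate ring of $\G$ has dimension
\[
\prod_{a=1}^r\prod_{b=1}^s\frac{\delta+a+b-1}{a+b-1}\ \ge\ \Big(\frac{\delta}{r+s}\Big)^{rs}.
\]
To an element $F$ of this space associate the function $F(\pi(\ev_{v_1}\wedge\dots\wedge\ev_{v_d}))$ on $(\A^n)^d$. It is a polynomial of degree at most $2\delta$ in each of the $nd$ coordinates. Such polynomials form a space of dimension at most $(3\delta)^{nd}$. Since $rs-nd=\kappa$, the assumption on $\delta$ makes the first space larger than the second. So some nonzero $F$ gives the zero function.

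Multiplication by $x_0^{R-2}$ induces a linear map $S_R^*\to E$. Through it, $F\circ\pi$ becomes a form of degree $\delta$ in the Pl\"ucker coordinates of $\Hilb{\PP^n}{d}$. This form vanishes at the sets of $d$ points of $\A^n$, hence on the smoothable component. The map $S_R^*\to E$ sends $H^0\mathcal O_{Z_U}(R)^*$ onto $E_1\oplus U^\perp$. By \eqref{eq:pi}, the value of the form at $Z_U$ is therefore $F([U^\perp])$ up to a nonzero scalar, and this is nonzero for general $U$.
\end{proof}

\begin{remark}
For $j=3$ we have $rs/\kappa=n+O(1)$. The least degree of an equation that detects the nonsmoothability of the general $Z_U$ thus lies between $2^{\lfloor(n-7)/6\rfloor}$ and $n^{O(n)}$. For $j=n$ the ratio $rs/\kappa$ is bounded, and an equation of polynomial degree exists. In between, Theorem \ref{thm:core} and the argument of Claim 3 show that the degree remains superpolynomial as long as $3\le j=o(n/\log n)$. Among these families, the hardest to recognize are those that exceed the dimension of the smoothable component by the smallest margin.
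\end{remark}

\begin{example}
Take $n=127$ and $j=3$, so that $L=20$. Let $U$ be a general space of $130$ quadratic forms in $127$ variables. The algebra $A_U$ has Hilbert function $(1,127,7998)$ and is not smoothable. By \cite{ER}, the Hilbert scheme of $8126$ points in $\PP^{127}$ is defined by quadrics in every embedding of degree $R>8126$. In each of these embeddings, $Z_U$ satisfies all the equations of the smoothable component of degree less than $2^{20}=1\,048\,576$.
\end{example}

\end{document}
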